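# Auctions with Dense Conflict Graphs: Independent Set is Hard to Approximate within $n/2^{(\log n)^{1/2+\varepsilon}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In an auction with bidder conflicts, a bidder derives value only if none of his competitors is served. Welfare maximization then contains the maximum independent set problem. The known algorithms are nearly optimal when each bidder has a constant number of competitors. Much less is known for general conflict graphs, where Khot and Ponnuswami proved hardness within $n/2^{(\log n)^{3/4+\varepsilon}}$ in 2006.

We lower the exponent from $3/4$ to $1/2$ under the same assumption, $\mathsf{NP}\not\subseteq\mathsf{BPTIME}(2^{\mathrm{polylog}\,n})$. For every $\varepsilon>0$ we show: (1) Independent set, clique, chromatic number and social welfare with conflicts cannot be approximated within $n/2^{(\log n)^{1/2+\varepsilon}}$. (2) With maximum degree $\Delta$, independent set and social welfare cannot be approximated within $\Delta/2^{(\log\Delta)^{\varepsilon}}$, even for $\Delta\ge 2^{(\log n)^{1-\varepsilon}}$.

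Both results come from a new PCP with $K$ queries, $2^{K^{\varepsilon}}$ accepting patterns, essentially optimal soundness, and length $2^{K^{1+\varepsilon}}$. We analyze it by degree lowering for Gowers norms.

## 1 Introduction

An advertiser may lose interest in a slot when a rival appears on the same page. Cheung, Henzinger, Hoefer and Starnberger [CHHS15] model such externalities by a conflict graph on the bidders. For maximum out-degree $\Delta$ they approximate social welfare within $O(\Delta\log\log\Delta/\log\Delta)$. They compare this with the $\Omega(\Delta/\log^4\Delta)$ hardness of independent set [Cha16].

That lower bound is proved for constant $\Delta$. It does not cover markets in which the number of competitors grows with the market. There the relevant question is one of the oldest in approximation algorithms: how much can be gained over the trivial ratio $n$ for independent set? We show that the gain is at most $2^{(\log n)^{1/2+\varepsilon}}$.

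### 1.1 Auctions with Bidder Conflicts

There are $n$ bidders, who form the vertices of a directed graph $G$. If bidder $i$ receives the item set $S_i$, his value is $v_i(S_i)$ when no out-neighbor of $i$ receives an item, and $0$ otherwise. Social welfare is the sum of these values.

Our lower bounds need only the simplest sponsored search instances. The graph is undirected, there are $n$ identical slots, and every bidder has value $1$ for a slot. The bidders with positive value form an independent set, so the optimal welfare is the independence number $\alpha(G)$.

We write $\chi(G)$ for the chromatic number. Logarithms are to base 2, and *quasi-polynomial* means $2^{\mathrm{polylog}}$.

### 1.2 Our Contribution

Our main result is a trade-off between the two sides of the gap.

**Theorem 1.** *Let $\beta\in(0,1)$ and $\varepsilon>0$. There is a randomized quasi-polynomial-time reduction from SAT that outputs an $n$-vertex graph $G$ such that, with probability $1-o(1)$:*

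- *if the formula is satisfiable, then $\chi(G)\le 2^{(\log n)^{\beta+\varepsilon}}$;*
- *if the formula is unsatisfiable, then $\alpha(G)\le 2^{(\log n)^{1-\beta+\varepsilon}}$.*

Since $\alpha(G)\chi(G)\ge n$, the choice $\beta=1/2$ gives the following.

**Corollary 2.** *Assume $\mathsf{NP}\not\subseteq\mathsf{BPTIME}(2^{\mathrm{polylog}\,n})$ and let $\varepsilon>0$. No polynomial-time algorithm approximates independent set, clique, chromatic number, or social welfare in sponsored search with bidder conflicts within $n/2^{(\log n)^{1/2+\varepsilon}}$.*

In terms of the degree we obtain a sharper bound, which persists almost up to polynomial degrees.

**Theorem 3.** *Under the same assumption, no polynomial-time algorithm approximates independent set, or social welfare with bidder conflicts, within $\Delta/2^{(\log\Delta)^{\varepsilon}}$ on graphs of degree at most $\Delta$. This holds even when the bound $\Delta$ is required to be at least $2^{(\log n)^{1-\varepsilon}}$.*

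The difficulty is to have very few accepting patterns and a short proof at the same time. Long codes give the former, but they are far too long. Hadamard codes are short, but low-degree polynomials pass the usual tests on them too often. We use Hadamard codes and exclude the polynomials in two steps.

- Section 2 builds a linear two-prover game in which no nonzero answer can be consistent, even if the provers share most of a question.
- Section 3 builds a test that queries a $k$-dimensional grid. The game lets us lower the degree of a cheating strategy one step at a time. No inverse theorem for Gowers norms is needed.

Section 4 turns the test into graphs. Besides standard inequalities we use three published results, each stated where it is needed: the hardness of minimum distance, the low-degree test of Arora and Sudan, and the repetition theorem of Dinur and Steurer.

### 1.3 Related Work

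The connection between PCPs and independent set is due to Feige et al. [FGLSS96]. Håstad [Hås99] proved hardness within $n^{1-\varepsilon}$, Feige and Kilian [FK98] extended it to chromatic number, and Zuckerman [Zuc07] derandomized both results. Under quasi-polynomial reductions, Khot [Kho01] obtained $n/2^{(\log n)^{1-\gamma}}$ for some $\gamma>0$. Khot and Ponnuswami [KP06] obtained $n/2^{(\log n)^{3/4+\varepsilon}}$ for both problems, which is the strongest earlier bound we know of.

The exponent $1/2$ was known for restricted algorithms. It appears in Feige's gap for the theta function [Fei97] and in Tulsiani's gap for the Lasserre hierarchy [Tul09]. On the algorithmic side, Feige [Fei04] achieves $O(n(\log\log n)^2/\log^3n)$; see also the recent work of Lovett [Lov26]. For constant degree, hardness was improved from $\Delta/2^{O(\sqrt{\log\Delta})}$ [Tre01] to $\Omega(\Delta/\log^2\Delta)$ [Cha16, BK19], which is nearly matched in [BGG18].

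We build on several earlier ideas.

- Hadamard codes over a linear outer game come from [Kho01]. Using the sum-check protocol [LFKN92] to make long linear equations local comes from [KP06], and passing a curve through all queried points comes from [ALMSS98].
- Graph and hypergraph tests, and their link to Gowers norms, are due to Samorodnitsky and Trevisan [ST00, ST09]. Summing components in which one prover gets a smaller question is in the spirit of Chan [Cha16].
- Games with advice appear in the work on 2-to-1 games [DKKMS18].
- Degree lowering through dual functions is due to Peluse [Pel19] and Peluse and Prendiville [PP24]. We also use the fact that products of dual functions are averages of dual functions; compare [CFZ14].
- The passage to graphs follows [FGLSS96, Zuc96, FK98, Tre01].

## 2 A Linear Game with Advice via Low-Degree Extension

Our starting point is the gap version of the minimum distance problem.

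**Fact A** ([CW12, AK14]; under randomized reductions [DMS03]). *Given a binary linear code of length $N$ and an integer $d\ge1$, it is $\mathsf{NP}$-hard to distinguish minimum distance at most $d$ (YES) from minimum distance greater than $2d$ (NO).*

We fix a constant $k\ge3$. By padding, $N=2^b$ is a power of two, and it is as large as we wish in terms of all constants. Put $m=b(b+1)+1=\Theta(\log^2N)$.

**Definition 1.** A *linear structure* consists of:

- a set of *points*;
- an $\mathbb F_2$-vector space $\Sigma$ with a nonzero linear form $\kappa$;
- a distribution over *contexts*. Each context $U$ has a distribution $\mu_U$ over points and an $\mathbb F_2$-linear space $S_U$ of functions $\mathrm{supp}(\mu_U)\to\Sigma$.

In its *advice game*, we draw $U$ and then independent points $p_1,\dots,p_k\sim\mu_U$. The first prover sees $(U,p_1,\dots,p_{k-1})$ and answers $\varphi\in S_U$. The second sees $(p_1,\dots,p_k)$ and answers an element of $\Sigma$. They win if $\varphi\ne0$ and the second answer equals $\varphi(p_k)$.

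We prove the following result.

**Theorem 4.** *From an instance of Fact A one can construct, in randomized time $2^{\mathrm{poly}(m)}$, a linear structure that has the following properties with probability $1-o(1)$.*

*(a) The number of contexts, the number of $k$-tuples of points, $|\Sigma^k|$ and every $|S_U|$ are at most $2^{m^{10}}$.*

*(b) For every $U$ and every nonzero $\varphi\in S_U$, we have $\Pr_{p\sim\mu_U}[\varphi(p)=0]\le1/2$.*

*(c) In the YES case there is a distribution over maps $\pi$ from points to $\Sigma$, each satisfying $\kappa(\pi(p))=1$ for all $p$, such that $\Pr_\pi[\pi|_U\notin S_U]\le N^{-1/3}$ for every $U$.*

*(d) In the NO case the advice game has value at most $1/N$.*

Section 2.1 produces a system of long linear equations. Section 2.2 makes it local, and Section 2.3 gives the analysis.

### 2.1 From Minimum Distance to Linear Equations

**Lemma 5.** *In randomized time $2^{O(m)}$ one can construct a matrix $C$ over $\mathbb F_2$, with rows indexed by $\{0,1\}^{m+5}$ and columns by $\{0,1\}^m$, such that with probability $1-o(1)$:*

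- *In the YES case there is a nonempty set $Z$ of vectors $z$ with $z_0=1$ such that, for every row $y$, at most an $N^{-1/2}$ fraction of $Z$ has $(Cz)_y=1$.*
- *In the NO case every $z\neq0$ has $(Cz)_y=1$ for at least a quarter of the rows.*

**Proof.** The $b$-th tensor power of a code raises its length and its minimum distance to the $b$-th power. Take the direct sum of $N$ copies of this power. Identify its $N^{b+1}<2^m$ positions with nonzero columns, and call these the *main* columns.

Let $\mathcal C$ be the space of vectors $z$ such that the main part of $z$ is a codeword, $z_0$ equals a fixed, uniformly chosen linear form of the main part, and all other entries vanish. Generate each row independently as the sum of two vectors. The first is uniform in $\mathcal C^\perp$. The second contains each main column independently with probability $\theta=(2d)^{-b}$.

Consider the NO case. If $z\notin\mathcal C$, then $(Cz)_y$ is a fair bit. If $0\ne z\in\mathcal C$, its main part has weight $w\ge1/\theta$, so
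$$\Pr[(Cz)_y=1]=\tfrac12\big(1-(1-2\theta)^w\big)>0.43.$$
By Hoeffding's inequality a given $z$ fails with probability at most $\exp(-2\cdot0.18^2\cdot2^{m+5})\le e^{-2\cdot2^m}$. A union bound over the $2^{2^m}$ vectors finishes this case.

In the YES case each copy contains a nonzero word of weight at most $d^b$. This gives $N$ vectors of $\mathcal C$ with disjoint main supports. Their entries $z_0$ are independent fair bits. Let $Z$ consist of those with $z_0=1$, so that $|Z|\ge N/3$ with probability $1-o(1)$.

For a given row, the $N$ events $(Cz)_y=1$ are independent, and each has probability at most $\theta d^b=1/N$. At least $t=\lceil\sqrt N/3\rceil$ of them occur with probability at most $1/t!=o(2^{-m})$. A union bound over the rows completes the proof. ∎

### 2.2 Construction

Let $\mathbb F$ be the field of size $q=2^{m^3}$, and put $M=2m+5$ and $D=3m+5$. The points are the pairs $(y,x)\in\mathbb F^{m+5}\times\mathbb F^m=\mathbb F^M$.

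Let $\Sigma=\mathbb F^{m+3}$, with components named $(c,a,g_0,\dots,g_m)$. The form $\kappa$ applies to the component $c$ a fixed $\mathbb F_2$-linear map $\mathbb F\to\mathbb F_2$ that sends $1$ to $1$. Let $\tilde C$ be the multilinear extension of $C$, and let $x^{i\to j}$ be $x$ with its $i$-th entry set to $j$.

*Checks.* A random check $\xi$ consists of a uniform point $(y,x)$ and $m^3$ independent uniform rows $y_j\in\{0,1\}^{m+5}$. It demands that $g_0(y_j,0)=0$ for all $j$, and that for all $i\in[m]$
$$
\begin{aligned}
c(y,x)&=a(0,0),\qquad a(y,x)=a(0,x),\\
a(y,x)&=(1+x_i)\,a(y,x^{i\to0})+x_i\,a(y,x^{i\to1}),\\
g_m(y,x)&=\tilde C(y,x)\,a(y,x),\\
g_{i-1}(y,x)&=g_i(y,x^{i\to0})+g_i(y,x^{i\to1}).
\end{aligned}\tag{1}
$$
These are homogeneous linear conditions on the values at $h=m^3+2m+3$ points $s_1,\dots,s_h$.

*Contexts.* Fix distinct $\theta_1,\dots,\theta_h\in\mathbb F$. A random context $U=(\xi,\gamma,v)$ consists of:

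- a random check $\xi$;
- a uniform curve $\gamma:\mathbb F\to\mathbb F^M$ of degree less than $h+k$ with $\gamma(\theta_j)=s_j$ for all $j$;
- a uniform nonzero $v\in\mathbb F^M$.

Put $\Gamma(\tau,\sigma)=\gamma(\tau)+\sigma v$. Let $\mu_U$ be the law of $\Gamma(\tau,\sigma)$ for uniform $\tau,\sigma\in\mathbb F$.

The space $S_U$ consists of the functions $\varphi$ on the image of $\Gamma$ that meet two conditions. First, $\varphi$ passes $\xi$. Second, each component of $\varphi\circ\Gamma$ is a polynomial of degree at most $D(h+k)$ in $\tau$ and at most $D$ in $\sigma$.

### 2.3 Analysis

We need the low-degree test in its list-decoding form. Appendix A recalls how this form follows from the basic one.

**Fact B** (Arora and Sudan [AS03]). *There is an absolute constant $c_0$ with the following property. Let $\delta\le1/2$ and $q\ge(DM/\delta)^{c_0}$. For every $g:\mathbb F^M\to\mathbb F$ there is a list of at most $(DM/\delta)^{c_0}$ polynomials of total degree at most $D$ such that, for every assignment of polynomials $g_\ell$ of degree at most $D$ to the lines $\ell$,*
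$$\Pr_{\ell,\ p\in\ell}\big[g_\ell(p)=g(p),\text{ and no listed }Q\text{ has }Q(p)=g(p)\big]\le\delta .$$

**Proof of Theorem 4.**

*Size and distance.* The $\mathbb F_2$-dimension of $S_U$ is $O(m^9)$, and a context is described by $O(m^7)$ bits. The other two quantities in (a) are $2^{O(m^4)}$. Part (b) is the Schwartz–Zippel lemma applied to $\varphi\circ\Gamma$.

*Completeness.* Choose $z\in Z$ uniformly and let $a$ be its multilinear extension in $x$. Define $c,g_m,\dots,g_0$ by (1), and let $\pi$ be the resulting tuple. All its components have degree at most $D$. Moreover $c\equiv z_0=1$, and $g_0(y,0)=(Cz)_y$ for every row $y$. So $\pi|_U\in S_U$ unless $z$ violates one of the $m^3$ rows of $\xi$. This has probability at most $m^3N^{-1/2}\le N^{-1/3}$.

*Soundness against polynomials.* We claim that in the NO case every nonzero tuple $Q$ of polynomials of degree at most $D$ satisfies
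$$\Pr_\xi[Q\text{ passes }\xi]\le(3/4)^{m^3}.\tag{2}$$
If some equation of (1) is not a polynomial identity, then $Q$ passes with probability at most $2D/q$, which suffices.

Otherwise $a$ is the multilinear extension of some $z\in\mathbb F^{2^m}$, and $z$ determines $Q$ linearly. Hence $z\ne0$ and $g_0(y,0)=(Cz)_y$. Expand $z$ in a basis of $\mathbb F$ over $\mathbb F_2$ and apply Lemma 5 to a nonzero component. At least a quarter of the entries of $Cz$ are nonzero, which gives (2).

*Soundness of the game.* Fix deterministic strategies. For each value of $p_{<k}=(p_1,\dots,p_{k-1})$, the second prover is a function $\pi:\mathbb F^M\to\Sigma$ of $p_k$. Apply Fact B with $\delta=N^{-2}$ to each of its components. Let $\mathcal L$ be the product of the resulting lists. It depends only on $p_{<k}$, and $|\mathcal L|\le2^{m(m+3)}$.

Write $p_i=\Gamma(\tau_i,\sigma_i)$. Let $\mathcal G$ be the event that $\tau_1,\dots,\tau_k,\theta_1,\dots,\theta_h$ are distinct. It fails with probability at most $k(h+k)/q$. Given $\mathcal G$, the values $\gamma(\tau_1),\dots,\gamma(\tau_k)$ are uniform and independent, even after fixing $\xi$, $v$ and all $\tau_i,\sigma_i$. Thus, given $\mathcal G$, the variables $\xi$, $v$, $p_{<k}$ and $\gamma(\tau_k)$ are independent.

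If the provers win, one of three events occurs.

1. We have $\varphi(p_k)=\pi(p_k)$, but no $Q\in\mathcal L$ takes this value at $p_k$. Given $\mathcal G$ and $p_{<k}$, the line $\gamma(\tau_k)+\mathbb Fv$ is uniform. The point $p_k$ is uniform on it even after fixing $\varphi$, since $\varphi$ does not depend on $\sigma_k$. So the restriction of $\varphi$ to this line is a randomized assignment of polynomials of degree at most $D$ to lines. By Fact B, the probability given $\mathcal G$ is at most $(m+3)\delta$.

2. Some $Q\in\mathcal L$ has $Q(p_k)=\varphi(p_k)$ but $Q|_U\ne\varphi$. Given $U$ and $p_{<k}$, the pair $(\tau_k,\sigma_k)$ is uniform. So this has probability at most $|\mathcal L|\,D(h+k+1)/q$.

3. Some $Q\in\mathcal L$ has $Q|_U=\varphi\neq0$. Then $Q$ is nonzero and passes $\xi$. By (2), the probability given $\mathcal G$ is at most $|\mathcal L|(3/4)^{m^3}$.

These bounds and $\Pr[\neg\mathcal G]$ sum to less than $1/N$. ∎

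## 3 A Test with Few Accepting Patterns via Degree Lowering

Fix a structure with properties (a)–(d), and put
$$L=m^{11},\qquad f=L^{2k^2+3},\qquad K=f^k,\qquad u=K\,L^{2k^2+1}.$$
All four numbers are polylogarithmic in $N$.

Let $\mathcal A$ be the set of arrays in $\{\pm1\}^{[f]^k}$ of the form $e\mapsto\prod_{i=1}^k b_{i,e_i}$ with $b_{i,j}=\pm1$. It is a group under pointwise multiplication, it contains the constant $-1$, and $|\mathcal A|\le2^{kf}$.

Our test reads one bit from each of $K$ tables and accepts if the answers lie in $\mathcal A$. The tables are required to be *odd*, a folding condition defined in Section 3.2.

**Theorem 6.** *Each table has at most $2^{uL}$ entries, and the following hold.*

- *In the YES case, each $\pi$ from Theorem 4(c) defines odd tables. For every fixed outcome of the test's coins, they are rejected with probability at most $uN^{-1/3}$ over $\pi$.*
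- *In the NO case, any odd tables are accepted with probability at most $2^{kf+1-K}$.*

Section 3.1 collects three standard facts. We describe the test in Section 3.2, explain it in Section 3.3, and analyze it in Section 3.4.

### 3.1 Box Averages in a Nutshell

Let $Z_1,\dots,Z_r$ be independent, and let $Z_i^0,Z_i^1$ be independent copies of $Z_i$. Suppose $|G_i|\le1$ and $G_i$ does not depend on $Z_i$. Then $r$ applications of Cauchy–Schwarz give, for every real function $H$ (see [BNS92]),
$$\Big|\mathbf E\,H(Z)\prod_{i=1}^rG_i(Z)\Big|^{2^r}\le\mathbf E\prod_{\omega\in\{0,1\}^r}H(Z_1^{\omega_1},\dots,Z_r^{\omega_r}).\tag{3}$$
By Jensen's inequality, (3) may also be applied conditionally and then averaged.

Let $S$ be a finite $\mathbb F_2$-space with dual $W$. For $A:W\to[-1,1]$ and $\varphi\in S$, put $\hat A(\varphi)=\mathbf E_z\,A(z)(-1)^{z(\varphi)}$. Put $\partial_hA(z)=A(z)A(z+h)$, and for a tuple $h$ let $\partial_h=\partial_{h_1}\cdots\partial_{h_r}$. For subspaces $H_1,\dots,H_r$ of $W$, define
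$$\mathrm{Box}(A;H_1,\dots,H_r)=\mathbf E_{z\in W,\ h_i\in H_i}\ \partial_hA(z).$$
This is symmetric in the subspaces. When they all equal $W$, it is the $2^r$-th power of the Gowers norm of order $r$. Fourier expansion gives
$$\mathrm{Box}(A;H_1,\dots,H_r,H)=\mathbf E_{h}\sum_{\varphi\perp H}\widehat{\partial_hA}(\varphi)^2.\tag{4}$$
In particular, a box average over at least one subspace is nonnegative. Hence, for $r\ge1$ and every $\varphi$,
$$\mathbf E_h\,\widehat{\partial_hA}(\varphi)^2=\mathbf E_{z\in W}(-1)^{z(\varphi)}\,\mathrm{Box}(\partial_zA;H_1,\dots,H_r)\le\mathrm{Box}(A;H_1,\dots,H_r,W).\tag{5}$$

### 3.2 The Test

Let $W_U$ be the dual of $S_U$. Let $X=X_1\oplus\dots\oplus X_k$ be the dual of $\Sigma^k$, and let $\kappa_1\in X_1$ be the copy of $\kappa$. A context $U$ and a tuple $p=(p_1,\dots,p_k)$ of its points define a pair of adjoint linear maps:
$$\iota^*:S_U\to\Sigma^k,\quad \iota^*\varphi=(\varphi(p_1),\dots,\varphi(p_k)),\qquad\qquad \iota:X\to W_U,\quad(\iota x)(\varphi)=x(\iota^*\varphi).$$

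A *query* is a $u$-tuple. Each coordinate is either a *context entry* $(U,z)$ with $z\in W_U$, or a *point entry* $(p,x)$ with $x\in X$. A *table* assigns $\pm1$ to every query. It is *odd* if adding $\kappa_1$ to the form $x$ in any one point entry flips the sign. There is one table $T_e$ for each $e\in[f]^k$.

**Algorithm 1: The grid test.**

1. For each $t\in[u]$ independently, draw a context $U_t$ and a tuple $p_t$ of $k$ independent points from $\mu_{U_t}$. Let $\iota_t$ be the associated map.
2. For each $(i,j,t)\in[k]\times[f]\times[u]$ independently, declare the triple *active* with probability $1/2$. Draw $z_{i,j,t}$ uniformly from $W_{U_t}$ if it is active, and from $X$ otherwise.
3. For each $e\in[f]^k$, form the query $q_e$ as follows. If none of the $k$ triples $(i,e_i,t)$ is active, coordinate $t$ is the point entry $(p_t,\sum_iz_{i,e_i,t})$. Otherwise it is the context entry $(U_t,\sum_iz_{i,e_i,t})$, where the inactive summands are first mapped by $\iota_t$.
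4. Accept if $(T_e(q_e))_{e}\in\mathcal A$.

### 3.3 Intuitions on the Test

An honest table evaluates all its forms on one global solution and adds the results. Its $K$ answers are determined by $kf$ bits.

A cheating table can be linear on each context. However, a point entry hides the context, so the table then makes errors on point entries. Whether a coordinate is a point entry depends on all $k$ indices of $e$. These errors therefore disturb the whole grid.

A better cheat would use a polynomial of degree less than $k$ on each context, chosen so that the polynomials agree on point entries. Differentiate such a polynomial along forms at the first few points until it becomes affine. Its linear part is an answer in the advice game, so it must be zero. The polynomial thus has lower degree than we assumed. Repeating the argument leaves a constant, which is not odd.

The analysis carries out this plan for arbitrary tables and exponentially small correlations. Each step multiplies the exponent by a power of $L$, which we can afford because $K$ is a much larger power of $L$.

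### 3.4 Analysis

Assume the NO case until the proof of Theorem 6. We work with $u'\le u$ independent coordinates, drawn as in Step 1. Write $\mathbf U=(U_t)$, $\mathbf p=(p_t)$ and $W=\bigoplus_tW_{U_t}$, and let $\iota:X^{u'}\to W$ act coordinatewise.

For $\varphi\in\bigoplus_tS_{U_t}$, let $|\varphi|$ be the number of nonzero coordinates. By Theorem 4(a), for every integer $w\ge1$,
$$\#\{\varphi:|\varphi|<w\}\le(1+u2^{m^{10}})^w\le2^{wL}.\tag{6}$$

A *context family* $A$ assigns a function $W\to[-1,1]$ to each $\mathbf U$. A *point family* $B$ assigns a function $X^{u'}\to[-1,1]$ to each $\mathbf p$. It is *odd* if adding $\kappa_1$ in any one coordinate flips its sign. For $2\le s\le k$ define
$$\Lambda_s=\mathbf E\Big[B(x)\prod_{0\ne\omega\in\{0,1\}^s}A^\omega(\iota x+\omega\cdot y)\Big].$$
Here the expectation is over $\mathbf U$, $\mathbf p$, and uniform $x\in X^{u'}$ and $y\in W^s$, and $\omega\cdot y=\sum_i\omega_iy_i$. Let $\lambda_s$ be the maximum of $|\Lambda_s|$ over odd point families $B$ and context families $A^\omega$. We want to bound $\lambda_k$.

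For any four functions, Fourier expansion gives
$$\mathbf E_{x,y,y'}\,B(x)A(\iota x+y)A'(\iota x+y')A''(\iota x+y+y')=\sum_\varphi\hat B(\iota^*\varphi)\hat A(\varphi)\hat A'(\varphi)\hat A''(\varphi).\tag{7}$$
We control the terms with large $|\varphi|$ by parallel repetition. In a *projection game*, the two questions and the first answer leave at most one acceptable second answer. The advice game is of this kind.

**Fact C** (Dinur and Steurer [DS14]). *If a projection game has value at most $\rho\le1$, its $w$-fold parallel repetition has value at most $\big(2\sqrt\rho/(1+\rho)\big)^{w/2}\le(4\rho)^{w/4}$.*

**Lemma 7.** *Let $B$ be a point family, not necessarily odd. Let $A,A',A'':W\to[-1,1]$ depend on $\mathbf U$ and on the first $k-1$ points of every coordinate. For every integer $w\geq1$,*
$$\mathbf E\sum_{|\varphi|\ge w}\big|\hat B(\iota^*\varphi)\hat A(\varphi)\hat A'(\varphi)\hat A''(\varphi)\big|\le2^{-w}.$$

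**Proof.** By Cauchy–Schwarz and Parseval, the square of the left side is at most
$$P=\mathbf E\sum_{|\varphi|\ge w}\hat B(\iota^*\varphi)^2\hat A(\varphi)^2.$$
Let the first prover pick $\varphi$ with probability at least $\hat A(\varphi)^2$. Let the second pick $\psi\in(\Sigma^k)^{u'}$ with probability at least $\hat B(\psi)^2$, and answer the $k$-th component of each coordinate. With probability at least $P$ they win at least $w$ of the $u'$ advice games.

Fix a set of $w$ coordinates. After fixing the other questions and the provers' coins, Fact C shows that all $w$ games are won with probability at most $(4/N)^{w/4}$. Hence $P\le u^w(4/N)^{w/4}\le4^{-w}$. ∎

If $B$ is odd and $\hat B(\iota^*\varphi)\ne0$, then $\kappa(\varphi_t(p_{t,1}))=1$ for every $t$, so $|\varphi|=u'$. By (7) and Lemma 7,
$$\lambda_2\le2^{-u'}.\tag{8}$$

For larger $s$, write $A$ for the family at the vertex $\omega=(0,\dots,0,1)$. The next lemma shows that $\Lambda_s$ is controlled by the Gowers norm of $A$ of order $s-1$. This is one order below the dimension of the cube.

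**Lemma 8.** *Let $3\le s\le k$ and let $w\ge1$ be an integer. If $|\Lambda_s|\ge2^{-w}$, then*
$$\mathbf E_{\mathbf U}\,\mathrm{Box}(A;\underbrace{W,\dots,W}_{s-1})\ge2^{-wL^{2s-2}}.$$

**Proof.** Let $H_i=\iota(X_i^{u'})$. It depends only on $\mathbf U$ and on the $i$-th point of each coordinate. For $0\le i\le s-2$, put
$$b_i=\mathbf E\,\mathrm{Box}(A;H_1,\dots,H_i,W,\dots,W),$$
with $s-1$ subspaces in total. We first bound $b_{s-2}$ from below, and then descend to $b_0$.

*Differentiating along the points.* Draw $a_i\in X_i^{u'}$ uniformly for $i\le s-2$. Replace $x$ by $x+\sum_ia_i$, and $y_i$ by $y_i+\iota a_i$. This does not change $\Lambda_s$. In characteristic 2, a factor with $\omega_i=1$ does not depend on $a_i$.

Condition on $\mathbf U,\mathbf p,x,y$ and apply (3) in the variables $a_i$. Only the four factors with $\omega_1=\dots=\omega_{s-2}=0$ remain. They come from $B$, $A$ and two further families $A',A''$. Absorb $\sum_ia_i^0$ into $x$, and rename $a_i^0+a_i^1$ as $a_i$. With $w'=2^{s-2}w+1$ we obtain
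$$2\cdot2^{-w'}\le\mathbf E\ \partial_aB(x)\ \partial_{\iota a}A(\iota x+y)\ \partial_{\iota a}A'(\iota x+y')\ \partial_{\iota a}A''(\iota x+y+y'),$$
where now $y,y'$ are uniform in $W$.

Expand the right side by (7). The tuple $a$ is independent of $(\mathbf U,\mathbf p)$, and $\iota a$ involves only the first $s-2$ points of each coordinate. So Lemma 7 applies for each fixed $a$, and the terms with $|\varphi|\ge w'$ contribute at most $2^{-w'}$. For the remaining terms, Cauchy–Schwarz, (5) and (6) give
$$2^{-2w'}\le\mathbf E\sum_{|\varphi|<w'}\widehat{\partial_{\iota a}A}(\varphi)^2\le2^{w'L}\,b_{s-2}.$$
Thus $b_{s-2}\ge2^{-wL^2}$.

*Replacing $H_i$ by $W$.* Let $1\le i\le s-2$, and expand $b_i$ by (4) with $H=H_i$. Here $h$ ranges over the other $s-2\ge1$ subspaces.

We have $\varphi\perp H_i$ exactly when $\varphi_t(p_{t,i})=0$ for all $t$. Given $\mathbf U$, the points $p_{t,i}$ are independent of each other and of $h$. By Theorem 4(b), this event has probability at most $2^{-|\varphi|}$. Using Parseval, (5) and (6), we get for every integer $j\ge1$
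$$b_i\le\mathbf E\sum_\varphi2^{-|\varphi|}\,\widehat{\partial_hA}(\varphi)^2\le2^{-j}+2^{jL}\,b_{i-1}.$$
If $b_i\ge2^{-v}$ for an integer $v\ge1$, the choice $j=v+1$ gives $b_{i-1}\ge2^{-(v+1)(L+1)}\ge2^{-vL^2}$. After $s-2$ such steps we reach $b_0\ge2^{-wL^{2s-2}}$. ∎

**Lemma 9.** *Let $3\le s\le k$ and let $w\ge1$ be an integer. If $\lambda_s\ge2^{-w}$, then $\lambda_{s-1}\ge2^{-wL^{2k}}$.*

**Proof.** Take families that attain $\lambda_s$. Let $\Phi(z)$ be the conditional expectation of the product of all factors other than $A$, given $\mathbf U$ and $\iota x+y_s=z$. Then $\Phi$ is a context family.

Given $\mathbf U$, the vector $\iota x+y_s$ is uniform. So if we replace $A$ by any context family $\Psi$, the value of $\Lambda_s$ becomes
$$\langle\Phi,\Psi\rangle=\mathbf E_{\mathbf U,z}\,\Phi(z)\Psi(z).$$

First take $\Psi=\Phi$. We have $\langle\Phi,\Phi\rangle\ge\langle\Phi,A\rangle^2\ge2^{-2w}$, so Lemma 8 applies to $\Phi$ with $2w$ in place of $w$.

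Next take
$$\Psi(z)=\mathbf E_{h\in W^{s-1}}\prod_{0\ne\omega\in\{0,1\}^{s-1}}\Phi(z+\omega\cdot h).$$
Then $\langle\Phi,\Psi\rangle$ is exactly the box average bounded in Lemma 8. Hence $\langle\Phi,\Psi\rangle\ge2^{-2wL^{2s-2}}\ge2^{-wL^{2k}}$.

Finally, write $\langle\Phi,\Psi\rangle$ as the form $\Lambda_s$ with $\Psi$ in place of $A$. Put $c=y_s$ and $y=(y_1,\dots,y_{s-1})$, and substitute $h=y+g$ with $g$ uniform in $W^{s-1}$. We get
$$\langle\Phi,\Psi\rangle=\mathbf E\Big[B(x)\prod_{0\ne\omega\in\{0,1\}^{s-1}}\tilde A^\omega_{c,g}(\iota x+\omega\cdot y)\Big],$$
where
$$\tilde A^\omega_{c,g}(z)=A^{(\omega,0)}(z)\,A^{(\omega,1)}(z+c)\,\Phi(z+c+\omega\cdot g).$$
Given $\mathbf U$, the pair $(c,g)$ is independent of $(\mathbf p,x,y)$. For each $\mathbf U$, fix the pair that maximizes the conditional expectation. This turns the $\tilde A^\omega$ into context families, so $\lambda_{s-1}\ge\langle\Phi,\Psi\rangle$. ∎

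Applying Lemma 9 for $s=k,\dots,3$ and comparing with (8), we conclude that
$$u'>wL^{2k^2}\quad\Longrightarrow\quad\lambda_k<2^{-w}.\tag{9}$$

**Proof of Theorem 6.** The bound on the number of entries follows from Theorem 4(a).

*Completeness.* Given $\pi$, assign to a point entry $(p,x)$ the bit $x(\pi(p_1),\dots,\pi(p_k))$. Assign to a context entry $(U,z)$ the bit $z(\pi|_U)$ if $\pi|_U\in S_U$, and $0$ otherwise. Let every table return $-1$ raised to the sum of the $u$ bits. These tables are odd because $\kappa(\pi(p))=1$ for all $p$.

Fix the coins of the test. Except with probability $uN^{-1/3}$, we have $\pi|_{U_t}\in S_{U_t}$ for every $t$. In that case $x$ and $\iota_tx$ receive the same bit. By linearity $T_e(q_e)=\prod_ib_{i,e_i}$, where $b_{i,j}$ is the sign given by the forms $(z_{i,j,t})_t$. So the test accepts.

*Soundness.* Let $\emptyset\ne R\subseteq[f]^k$, and put $\beta_R=\mathbf E\prod_{e\in R}T_e(q_e)$. We show that $|\beta_R|\le2^{-K}$.

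Fix $e\in R$. Let $Z_i$ consist of the activity bits and forms of the triples $(i,e_i,t)$, $t\in[u]$, and condition on all other coins. Every query $q_{e'}$ with $e'\ne e$ ignores some $Z_i$. By (3),
$$|\beta_R|^{2^k}\le\mathbf E\prod_{\omega\in\{0,1\}^k}T_e\big(q_e(Z_1^{\omega_1},\dots,Z_k^{\omega_k})\big).\tag{10}$$

Call coordinate $t$ *useful* if it is inactive in every $Z_i^0$ and active in every $Z_i^1$. This happens with probability $4^{-k}$, independently for each $t$. Let $w=2^kK+1$. Except with probability $\exp(-4^{-k}u/8)\le2^{-w}$, the number $u'$ of useful coordinates is at least $4^{-k}u/2>wL^{2k^2}$.

Condition on all activity bits and on everything in the other coordinates. In a useful coordinate, let $z_i^0\in X$ and $z_i^1\in W_{U_t}$ be the forms, and put
$$x=\sum_iz_i^0,\qquad y_i=z_i^1+\iota z_i^0.$$
These are independent and uniform. The query at $\omega=0$ has the point entry $(p_t,x)$. The query at $\omega\neq0$ has the context entry $(U_t,\iota x+\omega\cdot y)$. So the conditional expectation in (10) is a form $\Lambda_k$ whose point family is odd. By (9), the right side of (10) is at most $2^{1-w}$, and hence $|\beta_R|\le2^{-K}$.

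By Fourier inversion, each answer array has probability at most $2^{-K}\big(1+\sum_{R\ne\emptyset}|\beta_R|\big)\le2^{1-K}$. Summing over $\mathcal A$ completes the proof. ∎

## 4 Hard Conflict Graphs via Sampling

Run the test $r$ times independently, each time on its own $K$ tables, where $r$ is polylogarithmic in $N$. By a *proof* we mean a choice of all $rK$ odd tables. Since $uL=Kf/L$, a proof has at most $\ell=2^{Kf}$ bits. Put $\rho=2^{kf+1-K}$.

Sample $J=\ell\rho^{-r}$ independent coin sequences for the $r$ runs. The graph $G$ has vertex set $[J]\times\mathcal A^r$. A vertex prescribes one entry of each table. Two vertices are adjacent if, for some table, their prescriptions cannot both hold in an odd table.

The shifts by $\kappa_1$ partition the queries into orbits, and each orbit has exactly two odd assignments. Hence a vertex set is independent if and only if some proof agrees with all its vertices.

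**Lemma 10.** *In the YES case, some distribution over independent sets of $G$ covers each vertex with probability at least $|\mathcal A|^{-r}/2$. In the NO case, $\alpha(G)<6\ell$ with probability $1-o(1)$.*

**Proof.** In the YES case, take the tables of a random $\pi$. For each run draw a uniform array from $\mathcal A$, and multiply that run's table $T_e$ by entry $e$ of the array. The tables remain odd.

Fix a vertex. With probability at least $1-ruN^{-1/3}\ge1/2$, the original tables are accepted in all its runs. The modified answers are then uniform in $\mathcal A^r$. So the set of vertices that agree with the modified proof has the required distribution.

In the NO case, a fixed proof is accepted on at most $J\rho^r=\ell$ samples in expectation. By the Chernoff bound, it is accepted on $6\ell$ or more samples with probability at most $2^{-6\ell}$. There are at most $2^\ell$ proofs. A proof agrees with one vertex for each accepted sample and with no other vertex. ∎

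### 4.1 Unbounded Degree

**Proof of Theorem 1.** Choose $k\ge3$ with $1/k<\min\{\varepsilon,\beta/(1-\beta)\}$, and put $r=\lceil K^{\beta/(1-\beta)}\rceil$. Then $r\ge f$. Since $n=J|\mathcal A|^r$,
$$\log n=\Theta(rK),\qquad r=\Theta\big((\log n)^\beta\big),\qquad K=\Theta\big((\log n)^{1-\beta}\big),\qquad f=O\big((\log n)^{(1-\beta)/k}\big).$$
In particular, the reduction runs in quasi-polynomial time.

In the YES case, $\lceil4|\mathcal A|^r\ln n\rceil$ independent sets drawn as in Lemma 10 cover $G$ with positive probability. So
$$\log\chi(G)=O(kfr+\log\log n)\le(\log n)^{\beta+\varepsilon}.$$
In the NO case,
$$\log\alpha(G)\le Kf+3\le(\log n)^{1-\beta+\varepsilon}.$$
∎

**Proof of Corollary 2.** Apply Theorem 1 with $\beta=1/2$ and with $\varepsilon/2$ in place of $\varepsilon$. Let $a=2^{(\log n)^{1/2+\varepsilon/2}}$. In the YES case $\chi(G)\le a$ and $\alpha(G)\ge n/a$. In the NO case $\alpha(G)\le a$ and $\chi(G)\ge n/a$. Both gaps are at least $n/a^2$, which exceeds $n/2^{(\log n)^{1/2+\varepsilon}}$ for large $n$.

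Clique follows by complementation, and social welfare by Section 1.1. ∎

### 4.2 Bounded Degree

**Proof of Theorem 3.** Choose $k\ge3$ with $k>1/\varepsilon$, and let $r=1$ and $\eta=2^{-K}$. Then $\log n=O(Kf)$ and $\eta n\le\ell/2$.

Consider one table and one orbit of queries. The vertices that query this orbit split into two sides, according to the odd assignment they prescribe. The sides have the same size $t$, because $\mathcal A$ is closed under negation. The graph $G$ is the union of the complete bipartite graphs between such sides. There are at most $\ell$ of them, and each vertex lies in $K$.

Following Trevisan [Tre01], replace each of these graphs by the union of $K^3/\eta$ random perfect matchings between its sides. The resulting graph $G'$ has degree at most $\Delta=K^42^K$.

Let $a=\lceil\eta t\rceil$. There are at most $(e/\eta)^{2a}$ pairs of $a$-element subsets on opposite sides. One matching has no edge between a given pair with probability at most $e^{-\eta a}$. So some pair is joined by no edge with probability at most $(e/\eta)^{2a}e^{-K^3a}=o(1/\ell)$.

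With probability $1-o(1)$, every independent set of $G'$ therefore has fewer than $\eta t$ vertices on one side of each bipartite graph. Deleting these vertices removes at most $\eta Kn\le K\ell$ vertices, and leaves an independent set of $G$.

By Lemma 10, $\alpha(G')\ge J/2$ in the YES case, and $\alpha(G')\le(K+6)\ell$ in the NO case. For large $N$ the gap is
$$2^{K-O(kf)}=\Delta/2^{O(kK^{1/k})}>\Delta/2^{(\log\Delta)^\varepsilon},$$
and $\log\Delta\ge K\ge(\log n)^{1-\varepsilon}$. ∎

### 4.3 Discussion

The exponent $1/2$ arises from a balance. With $r$ runs, $\log n$ is about $rK$. The YES case loses about $r$ in the exponent, and the NO case loses about $K$, the logarithm of the proof length. A test with soundness $2^{-K}$ on a proof shorter than $2^{K^{1-\Omega(1)}}$ could be replaced by independent random queries only if the $K$ queries were nearly independent on a much larger scale than our construction provides, so going below $1/2$ would call for a different kind of test.

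We prove no matching algorithm. Our reductions are randomized and quasi-polynomial, as in [KP06], and we do not obtain the same bounds from $\mathsf P\ne\mathsf{NP}$ alone. We also leave open whether the $\varepsilon$ in the exponent can be removed.

## Appendix A: The List-Decoding Form of the Low-Degree Test

The basic theorem of [AS03] gives an absolute constant $c_1$ with the following property, provided $q$ is at least a fixed power of $DM/\delta$. If $\Pr[g_\ell(p)=g(p)]\ge\delta$, then $g$ agrees with a polynomial of degree at most $D$ on at least a fraction $\eta=(\delta/DM)^{c_1}$ of the points.

To derive Fact B, list all polynomials of degree at most $D$ that agree with $g$ on at least an $\eta/2$ fraction. Two such polynomials agree on at most a $D/q$ fraction. By inclusion–exclusion, the list has at most $4/\eta$ members once $c_0$ is large enough.

Call $p$ *explained* if $g(p)=Q(p)$ for a listed $Q$. Let $g'$ equal $p_1^{D+1}$ at explained points, where $p_1$ is the first coordinate of $p$, and let $g'$ equal $g$ elsewhere.

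Suppose the inequality in Fact B fails. Then $g'$ passes the test with probability at least $\delta$, so it agrees with some $Q$ of degree at most $D$ on at least an $\eta$ fraction of the points. Explained points account for at most $(D+1)/q\le\eta/2$ of this fraction. Hence $Q$ agrees with $g$ on a set of unexplained points of density at least $\eta/2$. But then $Q$ is listed and these points are explained, a contradiction.
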